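# Disks, Jets and the Mirror Symmetric Gamma Conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the mirror symmetric Gamma conjecture for every Fano manifold that has a test configuration with normal toric central fiber. The mirror is a Laurent polynomial whose coefficients count disks in the anticanonical cone. Its oscillatory integral over the positive real torus equals the pairing of Givental's $J$-function with the Gamma class, exactly and in all degrees. The proof uses no formula for the $J$-function.

## 1. Introduction

Givental [Gi1] predicted that the $J$-function of a Fano manifold $X$ is computed by oscillatory integrals on a mirror Landau–Ginzburg (LG) model. For $\mathbb P^2$, Gross [Gr] found a geometric mechanism behind this: the potential counts tropical disks, and the integral assembles them into curves. Overholser [Ov] extended the mechanism to descendent invariants. He left open its extension to higher dimensions, its explanation outside tropical geometry, and the meaning of the harmonic sums in the vertex multiplicities. Those sums are Taylor coefficients of products of truncated Gamma functions $\prod_{k\le N}(k+\alpha)^{-1}$.

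The form of Givental's prediction that accounts for the Gamma function is the *mirror symmetric Gamma conjecture* [Ir1, KKP, GI, AGIS]. As stated in [Ir3, §3], it asserts that a Laurent polynomial mirror $W$ with positive coefficients satisfies
$$\int_{\mathbb R_{>0}^n}e^{-W/z}\,\frac{dx}{x}=\int_X\big(z^{c_1}z^{\deg/2}J_X(0,-z)\big)\cup\widehat\Gamma_X\qquad(z>0).\tag{1.1}$$

Iritani proved this for toric manifolds and their complete intersections [Ir1, Ir2]. Versions are known for flag varieties [Ch], for del Pezzo surfaces of degree at least three [FWZ], and for pairs covered by You's relative mirror theorem [Yo]. For general $X$, what has been understood is the integral over the *compact* torus, by work of Tonkonog, Mandel and Johnston [To, Ma, Jo]. That integral sees only the $H^0$-component of $J_X$.

We prove (1.1) whenever $X$ has a toric test configuration (Definition 2.1). The starting point is Givental's heuristic that the right side is the equivariant volume of the space of holomorphic disks in $X$; see [Gi1], and [GI] for $\mathbb P^n$. We make this precise using jet spaces. Volumes are nonnegative, and this positivity forces the cycle of integration to be $\mathbb R^n_{>0}$.

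### 1.1. Results

1. For every Fano manifold, limits of jet volumes assign a nonnegative function to each cylinder in the arc space. These functions satisfy a divisor relation whose coefficients count disks (Theorem 4.6).
2. The function assigned to the whole arc space has the right side of (1.1) as its asymptotic expansion (Theorem 5.1).
3. A toric test configuration determines a Laurent polynomial $W$ with nonnegative integer coefficients. It satisfies (1.1), and its period is the quantum period of $X$ (Theorem 8.1).
4. For such $X$, and for their deformations, (1.1) holds for *every* positive weak LG model whose exponents generate the lattice and whose Newton polytope has $0$ in its interior (Corollary 8.2). The Gamma conjecture for anticanonical Calabi–Yau hypersurfaces follows (Corollary 8.3).

### 1.2. Overview

Section 2 fixes notation. Section 3 describes finite-dimensional models for spaces of disks and defines multiplicities. Section 4, which contains the main estimates, constructs the volumes. Section 5 compares them with Gromov–Witten theory. Up to this point $X$ is any Fano manifold. Section 6 constructs the potential, Section 7 writes the volumes as integrals, and Section 8 concludes.

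### 1.3. Remarks

The hypothesis holds whenever the anticanonical ring has a full-rank valuation with finitely generated saturated value semigroup [An]. It holds for all spherical Fano manifolds [AB]. It does not require rationality or a group action: a smooth cubic threefold $x_1x_2x_3=x_0^3+x_4f$, with $f$ quadratic, satisfies it.

We do not treat toric degenerations that are not test configurations, nor the version of (1.1) with an arbitrary Kähler parameter.

The local models are those of Grinberg–Kazhdan and Drinfeld [GK, Dr]. Section 5 follows Givental's graph space method [Gi2] and Braverman's use of based quasimaps for flag varieties [Br]. The ring of Section 6 is modeled on the mirror algebras of [GS, KY]. Budur [Bu] has recently constructed a mirror algebra from contact loci in loop spaces, and we claim no priority for that idea. We expect these rings to agree, but neither prove nor use this. The positivity argument in Section 7 goes back to Krivine [Kr] and to the ring theorem of Vershik and Kerov.

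## 2. Preliminary definitions

Let $X$ be a smooth complex Fano variety of dimension $n\ge1$, with Chern roots $\delta_i$. Set $\widehat\Gamma=\prod\Gamma(1+\delta_i)$, $J_0=1$, and
$$J_d=\sum_{c_1\cdot\beta=d}\mathrm{ev}_*\frac{[\overline M_{0,1}(X,\beta)]^{\rm vir}}{1+\psi},\qquad Z_X(Q)=\sum_{d\ge0}Q^d\int_X\widehat\Gamma\,Q^{-c_1}J_d .$$
This series converges for all $Q>0$, and for $Q=1/z$ it is the right side of (1.1) [Ir3, §5]. The *quantum period* $G_X$ is defined by letting $G_X(-Q)$ be the $H^0$-component of $\sum Q^dJ_d$. A Laurent polynomial $W$ is a *weak LG model* if $G_X(Q)=\sum_k[W^k]_0Q^k/k!$, where $[\,\cdot\,]_0$ is the constant term.

Let $R=\bigoplus_w R_w$ with $R_w=H^0(X,-wK_X)$, and let $Y=\operatorname{Spec}R$. The complement $Y^\circ$ of the vertex is a $\mathbb C^*$-torsor over $X$, and it carries a volume form $\Omega$ of degree one. Choose generators $\theta_0,\dots,\theta_r$ of $R$, of degrees $\mathbf w=(w_i)$. Let $I$ be the ideal of $Y\subset\mathbb C^{r+1}$.

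**Definition 2.1.** $X$ has a *toric test configuration* if, for some choice of generators and some $\omega\in\mathbb Z^{r+1}$, the terms of lowest $\omega$-weight of elements of $I$ form the ideal of a normal toric variety $Y_0=\operatorname{Spec}\mathbb C[\sigma^\vee\cap M]$, on which each coordinate $\theta_i$ is a character $u_i\in M$.

An *arc* is a nonzero holomorphic germ $\gamma:(\mathbb C,0)\to Y$ in the variable $t$. Functions act on arcs by $u\cdot\gamma=(u^{w_i}\gamma_i)$. Since $X$ is proper, $\gamma=t^d\cdot g$ with $g(0)\in Y^\circ$ for a unique $d\geq0$, the *order* of $\gamma$.

**Definition 2.2.** Take an irreducible closed subvariety of the jet space $J_mX$ that is invariant under rescaling of $t$. Its preimage $C$ among the arcs in $Y^\circ$ is a *cylinder of order zero and level $m$*. Its *center* is its image in $X$. Its class $[C]\in H^*(X)$ is its equivariant class in $H^*_{\mathbb C^*}(J_mX)$, with the equivariant parameter set to $1$.

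A *cylinder of order $d$* is a set $t^dC$, and we put $\operatorname{codim}t^dC=\operatorname{codim}C+d$. We write $\mathbf 1$ for the cylinder of all arcs of order zero.

For a cylinder $C$ and $0\ne\theta\in R_w$, let $\operatorname{ord}_C\theta$ be the vanishing order of $\theta(\gamma)$ for general $\gamma\in C$. Let $\theta_C$ be the coefficient of $t^{\operatorname{ord}_C\theta}$ in $\theta(\gamma)$.

## 3. Disks

### 3.1. Local models

A *chart* consists of a splitting $(y,y')$ of the coordinates with $y\in\mathbb C^{n+1}$, a vector $F$ of $r-n$ homogeneous elements of $I$, and a homogeneous polynomial $s$ of positive degree, such that
$$\Delta:=s\det(\partial F/\partial y')\notin I.$$
Put $\Psi=s\operatorname{adj}(\partial F/\partial y')$. The sets $\{\Delta\neq0\}$ for finitely many charts cover $Y^\circ$.

Fix a germ $\gamma_0:(\mathbb C,0)\to\mathbb C^{r+1}$ with $\Delta(\gamma_0)\not\equiv0$. Fix a small closed disk on which $\Delta(\gamma_0)$ has no zero other than $0$. By a *disk* we mean a map $\gamma$ on this domain, with absolutely convergent Taylor series, that is close to $\gamma_0$. Let $q$ be the Weierstrass polynomial of $\Delta(\gamma)$. For $m\ge2$ put
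$$\mu=(tq)^m,\qquad\xi=(q,\ y\bmod\mu q,\ y'\bmod\mu),\qquad h=F(\gamma)\bmod\mu q .$$

**Lemma 3.1.** *The pair $(\xi,h)$, together with the quotients of $y$ and $F(\gamma)$ on division by $\mu q$, identifies the space of disks locally with the product of a Banach space and the finite type scheme*
$$\mathcal V:\qquad\Delta(\xi)\equiv0\bmod q,\qquad\Psi(\xi)\big(F(\xi)-h\big)\equiv0\bmod\mu q .$$
*If $\gamma_0$ is an arc, the disks in $Y$ correspond to $\mathcal Y=\{h=0\}\subset\mathcal V$.*

*Proof.* This is the argument of [Dr], with a right-hand side. Near the base point $\Delta/q$ is a unit, so the second equation gives $F\equiv h\bmod\mu$. It follows that the equations do not depend on the representatives of the residues.

Conversely, take a solution and lifts $y,h$ of the residues. Take a lift $y_1'$ that differs from $y'_0$ by a polynomial of degree less than $\deg\mu$. After multiplication by $\Psi/\mu q$, the equation $F(y,y_1'+\mu\eta)=h$ reads
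$$\eta_0+(\Delta/q)\,\eta+O(\eta^2)=0,$$
where $\eta_0$ vanishes at the base point. The implicit function theorem gives a unique small solution $\eta$. Finally, $F=0$ defines $Y$ near the boundary values of an arc $\gamma_0$, so $F(\gamma)=0$ implies that $\gamma$ maps to $Y$. ∎

We always take $m$ large. Conditions on finitely many Taylor coefficients of $\gamma$ at the roots of $tq$ are then constructible conditions on $\xi$. These roots include the *base points* of $\gamma$, where it meets the vertex. Increasing $m$ changes the model by a smooth factor.

We also use *factorization*. At any nearby point, the Chinese remainder theorem splits the germs of $\mathcal Y\subset\mathcal V$ into products of germs $\mathcal Y_a\subset\mathcal V_a$, one for each distinct root $a$ of $tq$. Up to a smooth factor, $\mathcal Y_a\subset\mathcal V_a$ is the model for the germ of $\gamma$ at $a$.

**Lemma 3.2.** *$\mathcal Y$ has pure dimension and is smooth at disks without base points. Let $a_i$ be distinct points and $C_i$ cylinders, with $\operatorname{ord}_{C_i}\Delta>0$ whenever $a_i\ne0$. The disks with germ in $C_i$ at $a_i$, and with no base points elsewhere, have pure codimension $\sum\operatorname{codim}C_i$.*

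*Proof.* Write such a disk as $u\cdot g$, where $u=\prod(t-a_i)^{d_i}$ and $d_i$ is the order of $C_i$. The disks $g$ in $Y^\circ$ form a Banach manifold, on which the jet conditions have codimension $\sum\operatorname{codim}C_i-\deg u$.

The map $g\mapsto y(u\cdot g)$ is injective, because $y$ is a coordinate system on $Y$ along the boundary circle. Its differential is a matrix of functions. Since $\Omega$ has degree one, the determinant of this matrix is $u\cdot(dy/\Omega)(\gamma)$. The number $e$ of zeros of $(dy/\Omega)(\gamma)$ is constant near $\gamma_0$. Our locus therefore has codimension $e+\sum\operatorname{codim}C_i$ in the space of all $y$. By Lemma 3.1, its dimension in $\mathcal Y$ is a constant minus $\sum\operatorname{codim}C_i$.

If the base points are allowed to move, this constant is attained exactly when they are all simple. Every disk is a limit of such disks, by splitting the roots of $u$. ∎

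Let $\mathcal Y_C$ be the closure of the set of disks whose germ at $0$ lies in $C$. Let $\overline C$ be the set of arcs $\gamma_0$ that lie in their own $\mathcal Y_C$. Using finitely many charts, one sees that the arcs of a given order in $\overline C$ form a finite union of cylinders. A cylinder $E\subset\overline C$ other than $C$ has larger codimension than $C$, and $\overline E\subset\overline C$ by factorization.

**Lemma 3.3.** *There is a constant $K$ with the following property. For $o\in X$ and $m\ge1$, let $C_{o,m}$ be the cylinder over the constant $m$-jet at $o$. Then $t^d\mathbf 1\subset\overline{C_{o,m}}$ for some $d\le Km$. In particular, the closure of every cylinder contains some $t^d\mathbf 1$.*

*Proof.* There is a very free rational curve of bounded degree through every point of $X$ [Ko2, IV.3, V.2]. Compose it with a cover of degree $m+1$ that is totally ramified over $o$. The resulting curve $f$ has anticanonical degree $d\le Km$ and constant $m$-jet at $0$. The bundle $f^*T_X(-m-1)$ is globally generated, so we can deform $f$, keeping the jet, until $f(\infty)$ is a general point.

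Attach any free curve $g$ there, with $g(0)=f(\infty)$. The resulting nodal curve can be smoothed keeping the jet, because the relevant $H^1$ vanishes. In the coordinate of $g$, the lifts of the smoothings to $Y$ converge to $t^d\cdot g$. The jets of such $g$ are dense in every $J_NX$, which proves the first claim.

By invariance under rescaling, every cylinder of order zero contains some $C_{o,m}$. ∎

### 3.2. Multiplicity

Let $\mathcal Y_C^\circ$ be the union of the components of $\mathcal Y_C$ whose general disk has no base point away from $0$.

**Definition 3.4.** Let $\operatorname{codim}E=\operatorname{codim}C+1$. Define $\operatorname{Mult}(\theta,C;E)$ to be the coefficient of $E$ in the divisor of $\theta_C$ on $\mathcal Y_C^\circ$, computed at a general arc of $E$. Set
$$\theta\circ C=\sum_E\operatorname{Mult}(\theta,C;E)\,E .$$

The multiplicity counts the disks with $\theta_C$ equal to a small constant in a slice transverse to $E$, so it does not depend on the chart. The sum is finite because the order of $E$ is at most its codimension. Clearly $\theta\circ(tC)=t(\theta\circ C)$.

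**Lemma 3.5.** *For $\theta\in R_w$, the other components of $\mathcal Y_C$ contribute exactly $w\cdot tC$ to the divisor of $\theta_C$.*

*Proof.* Suppose the general disk of a component has $k\ge1$ base points away from $0$, and that the component contains $E$. Removing these base points shows that $t^{-k}E\subset\overline C$. This cylinder has codimension $\operatorname{codim}C+1-k$, so $k=1$ and $E=tC$. The component consists of the disks $(t-a)\cdot\gamma$ with $\gamma\in C$. On it $\theta_C$ is a unit times $a^w$. ∎

## 4. Volumes

In this section $A$ and $K$ denote large constants independent of $N$. Estimates in $Q$ are uniform on each interval $(0,Q_1]$.

### 4.1. Definitions

Let $\mathbb A_N$ be the space of $N$-jets in $\mathbb C^{r+1}$. Give the coefficient $\gamma_{i,k}$ of $t^k$ in $\gamma_i$ the weight $w_i\lambda+k$. For a cylinder $C$ of order zero, let $C_N\subset\mathbb A_N$ be the closure of its $N$-jets. Write $Y_N=\mathbf 1_N$. This is a component of $J_NY$, of dimension $(n+1)(N+1)$.

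A bihomogeneous subvariety $V\subset\mathbb A_N$ has an equivariant multiplicity $e_V(\lambda)$ at the origin. It is additive on cycles and unchanged by Gröbner degeneration. For a coordinate subspace it is the product of the inverse weights. Hence
$$e_V(\lambda)=\int_0^\infty e^{-\lambda\tau}v_V(\tau)\,d\tau\quad\text{with }v_V\ge0.$$
If $f$ is a nonzero function on $V$ of weight $w\lambda+k$, then
$$(w\partial_\tau+k)\,v_V=v_{\operatorname{div}f}\qquad(\tau>0).\tag{4.1}$$
We normalize by
$$\ell_N(V;Q)=(N!)^{n+1}\,v_V\big(\log(N/Q)\big),$$
and abbreviate $\ell_N(C_N;Q)$ to $\ell_N(C;Q)$.

Let $\deg V=\lim_{\lambda\to\infty}\lambda^{\dim V}e_V(\lambda)$ be the weighted degree, which depends only on the first grading. By Bézout's theorem, the components of codimension $j$ in an intersection of $V$ with hypersurfaces of bounded degree have total degree at most $A^j\deg V$. Forgetting $j$ coordinates also multiplies degrees by at most $A^j$.

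The *order* $d$ of $V$ is the least $k/w_i$ for which $\gamma_{i,k}$ is nonzero on $V$. By (4.1), $e^{d\tau}v_V$ is nondecreasing. Degeneration to coordinate subspaces gives
$$v_V(\tau)\le\deg V\cdot e^{-d\tau}\,\frac{\tau^{\dim V-1}}{(\dim V-1)!}.\tag{4.2}$$

### 4.2. Estimates

**Lemma 4.1.** *We have $\deg Y_{N+1}\le A\deg Y_N$. For every cylinder $C$ of order zero and level $m\ge1$, and all $N\ge Km$,*
$$\deg C_N\ge A^{-m}\deg C_m\cdot\deg Y_{N-Km}.$$

*Proof.* The first claim is Bézout's theorem applied to $Y_N\times\mathbb C^{r+1}$.

For the second, cut $C_m$ by general forms of degree $\operatorname{lcm}(w_i)$. This leaves at least $\deg C_m$ orbits of $\mathbb C^*$ in $J_mY^\circ$. By Bézout, it suffices to bound from below the degree of the closure of the $N$-jets over one orbit. Rescaling $t$ degenerates this variety to a cycle containing the corresponding variety $V$ for a constant jet.

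Let $\gamma\in C_{o,m}$. There is a polynomial $u$ of degree at most $m$ and norm one with $u\cdot\gamma\in V$. Passing to the limit in Lemma 3.3, for every $g\in\mathbf 1$ there is a nonzero such $u$ with $ut^d\cdot g\in V$. Now $V$ is stable under multiplication by $\epsilon+t^{m+1}u'$ for all $u'$ and $\epsilon\neq0$, and hence by $t^{m+1}u'$. So $t^{d'}\cdot g\in V$ for all $g$, where $d'=d+2m+1$.

Intersect $V$ with the locus of order at least $d'$, divide by $t^{d'}$, and truncate to level $N-Km$, enlarging $K$. The image lies in $J_{N-Km}Y$ and contains its component $Y_{N-Km}$. These operations involve $O(m)$ coordinates, so $\deg Y_{N-Km}\le A^m\deg V$. ∎

**Lemma 4.2.** *Let $C$ have order zero, codimension $j$ and level $m$, with $1\le m\le N$. As $Q\to0$, the function $\ell_N(C;Q)$ differs by $o(1)$ from*
$$\ell_N^{\rm cl}(C;Q)=\int_XQ^{-c_1}[C]\,N^{c_1}\prod_{k=1}^N\prod_i(1+\delta_i/k)^{-1},$$
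*which tends to $\int_X\widehat\Gamma Q^{-c_1}[C]$ as $N\to\infty$. Moreover, with $A$ independent of $C$,*
$$\ell_N(C;Q)\le A^mN^j\deg C_m\cdot(N^2+|\log Q|)^n.$$

*Proof.* The polynomial part of $v_{C_N}$ comes from the pole at $\lambda=0$. It is computed by localization along the constant jets. The normal bundle there has Chern roots $k$ and $k+\delta_i$, for $1\le k\le N$. This gives $\ell_N^{\rm cl}$, and its limit is Gauss's product formula for $\Gamma$.

By monotonicity it suffices to prove the bound for $\tau\ge N^2$. Shifting the contour of the inverse Laplace transform bounds the nonpolynomial part by $A^N\deg C_m\cdot e^{-\tau/A}$, which is negligible.

For the polynomial part, degenerate $C_m$ in the coordinates with $k\ge1$. Its localized class becomes a sum of terms $[Z]/\prod(w_ic_1+k)$. The subvarieties $Z\subset X$ have total degree at most $A^m\deg C_m$. Each product has $b\ge(n+1)m-j$ factors, and each $k$ occurs at most $r+1$ times. Thus
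$$\frac{(m!)^{n+1}}{\prod k}\le\frac{((n+1)m)!\,(r+1)^b}{b!}\le A^mN^j.$$
The remaining factors are characteristic classes. Their integral over $Z$ is at most $A(\tau+\log N)^n\deg Z$. ∎

Fix finitely many homogeneous vector fields $\zeta$ on $Y$, of nonnegative degree, that span the tangent spaces of $Y^\circ$. We say that an irreducible bihomogeneous $V\subset J_NY$ has *level $m$* if it is stable under multiplication by units and tangent to the fields $t^k\zeta$ for all $k>m$. If $V$ has order zero, it is then $C_N$ for a cylinder $C$ of level $m$.

Fix a small $\varepsilon>0$, and let $V$ have level $m$ and order $d\le\varepsilon N$. The leading coefficients of a general point of $V$ form a point of $Y^\circ$. Since $\mathbb C^*$ acts freely there, $d$ is an integer. Write $\gamma=t^d\cdot g$. Call the coefficients $g_{i,k}$ *low* if $k\le N-Kd$, and *top* otherwise. In the variable $g$, the field $t^k\zeta$ becomes $t^{k+d\deg\zeta}\zeta$. So the projection of $V$ to the low coefficients is dense in $C'_{N-Kd}$ for a cylinder $C'$ of level $m+Kd$. We call $t^dC'$ the *leading cylinder* of $V$.

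A family of cylinders $t^dC$ is *bounded* if $d$, the level $m$ and $\deg C_m$ are bounded. For bounded $C$ we have $\deg C_N\le A\deg Y_N$, by Bézout.

We write $\tilde\ell_N(t^dC;Q)$ for any function obtained as follows. Take $N-N'\geq0$ bounded. Average $Q^d\ell_{N'}(C;Qe^\eta)$ over a probability measure on $\eta\ge-A/N$ with mean $O(1/N)$, and multiply by a constant $1+O(1/N)$.

**Lemma 4.3.** *Let $V$ be an effective cycle in $J_NY$ of dimension $\dim Y_N-j$. Suppose that $j$, the levels of its components, and $\deg V/\deg Y_N$ are bounded. Then*
$$\ell_N(V;Q)=\sum_\alpha\kappa_\alpha\,N^{\,j-\operatorname{codim}E_\alpha}\,\tilde\ell_N(E_\alpha;Q)+O(Q^{1/2}/N),$$
*where the cylinders $E_\alpha$ are bounded and the $\kappa_\alpha$ are positive integers with bounded sum.*

*Each component of $V$ of bounded order contributes its leading cylinder. The corresponding $\kappa_\alpha$ is its multiplicity times the degree of its general fiber over the low coefficients. The other $E_\alpha$ arise from these by repeatedly passing to the leading cylinder of a proper subvariety.*

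*Proof.* Consider a component of order $d$ with $0<d\le\varepsilon N$. Order the monomials in the top variables first by degree and then lexicographically, with larger $k$ coming first. Degenerate the ideal to its leading terms, treating the low variables as coefficients. The limit is a sum of varieties $V'\times(\text{coordinate subspace})$, with $V'\subset C'_{N-Kd}$. The multiplicities of the terms with $V'=C'_{N-Kd}$ add up to the degree of the general fiber.

Our vector fields send each top variable to an affine function of smaller top variables. They therefore preserve the ideal of leading coefficients of each monomial. So every $V'$ has level $m+Kd$.

Repeat the process on each $V'$ of positive order. Stop when the order is zero or the accumulated order exceeds $\varepsilon N$. The terms of the second kind have total degree at most $A^N$. By (4.2), they contribute at most $(A\tau)^{(n+1)(N+1)}e^{-\varepsilon N\tau}$ to $\ell_N$, where $\tau=\log(N/Q)$. This is $O(Q/N)$.

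A term of the first kind, with accumulated order $d$, contributes to $e_V(\lambda)$ the product of $\kappa\,e_{C_{N-Kd}}(\lambda+d)$ and some inverse top weights. Here $C$ has level $m'=m+Kd$. If $C$ has codimension $j'$, the number of top weights is $(n+1)Kd-j+j'$. Each has the form $w_i(\lambda+d)+k$ with $N-Kd<k\le N$. Its inverse acts on $v$ as $1/k$ times convolution with an exponential distribution of mean $w_i/k$. For bounded $d$, this gives the stated term.

It remains to bound these terms. Degree is conserved by degeneration, so for each $d$
$$\sum\kappa\deg C_{N-Kd}\le A^{d+1}\deg Y_N.$$
Both parts of Lemma 4.1 then give
$$\sum\kappa\deg C_{m'}\le A^{d+1}.$$
This proves the boundedness claims. By Lemma 4.2, the terms of order $d$ contribute at most
$$A\,(AQ/N)^dN^j(N^2+|\log Q|)^n.$$
The sum of these bounds over $d>j+2n$ is $O(Q^{1/2}/N)$. ∎

### 4.3. The divisor relation

**Lemma 4.4.** *Let $C$ range over a bounded family of cylinders of order zero. Let $V\subset C_N$ have bounded level and bounded order. For large $N$, the leading cylinder of $V$ lies in $\overline C$.*

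*Proof.* Choose $\theta'$ of bounded degree with $\operatorname{ord}_C\theta'=0$. First let $V$ be a component of $\operatorname{div}\theta'_C$ of positive order. Its multiplicity is bounded by Lemma 4.3. So through a general point $t^d\cdot g$ of $V$ there is a curve germ in $C_N$ on which $\theta'_C$ vanishes to bounded order.

Use a chart with $\Delta(g(0))\ne0$, so that $\deg\mu q$ is bounded. Let $\xi_0$ be the image of our point. Along the curve, $F(\gamma)$ is divisible by $t^{N+1}$, and $\mu q$ tends to a power of $t$. Hence $h$ vanishes to order at least $N/A$ along the curve. The same is then true of the ideal $\mathfrak a$ generated by the equations of $\mathcal Y$ and of $C_m$.

Suppose that $\xi_0\notin\mathcal Y_C$. Then there is a polynomial $f$ with $f(\xi_0)\neq0$ such that $f\theta'_C$ vanishes on the zero set of $\mathfrak a$. By the effective Nullstellensatz [Ko1], $(f\theta_C')^k\in\mathfrak a$ for some $k$ that depends only on the number of variables and the degrees of generators of $\mathfrak a$. This bounds $N$.

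In general, if $V$ has positive order, it lies in a component $B$ of $\operatorname{div}\theta'_C$. If $B$ has order zero, it comes from a bounded cylinder in $C$ with smaller center. Otherwise its leading cylinder $t^dC'$ is bounded and lies in $\overline C$, and $V$ projects to a subvariety of $C'_{N-Kd}$ of smaller order. We conclude by induction on the order of $V$ and the dimension of the center. ∎

**Proposition 4.5.** *There is a constant $c_X$ with the following property. Let $C$ have order zero, let $0\ne\theta\in R_w$, and put $j=\operatorname{codim}C+1$. Apply Lemma 4.3 to the divisor $V$ of $\theta_C$ on $C_N$. For large $N$, every $E_\alpha$ has codimension at least $j$, and*
$$\sum_{\operatorname{codim}E_\alpha=j}\kappa_\alpha E_\alpha=\theta\circ C+c_Xw\cdot tC .$$

*Proof.* By Lemma 4.4, the leading cylinders of the components of $V$ lie in $\overline C$ and have codimension at least $j$. All other $E_\alpha$ have codimension greater than $j$. The terms of order zero agree by definition. So fix $E\subset\overline C$ of positive order and codimension $j$, and let $\kappa$ be its coefficient on the left.

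*Step 1: $\kappa$ counts solutions of a perturbed system.* Choose a chart in which $\Delta$ does not vanish identically on the center of $C$. Choose a very general point $\xi_0$ of $E$. Write $F(\gamma)=t^{N+1}\varphi$, and put $\bar\varphi=\varphi\bmod\mu q$. By Lemma 3.1, up to smooth factors, $C_N$ is the closure $\mathcal C_N$ of
$$\{(\xi,\bar\varphi):\ (\xi,t^{N+1}\bar\varphi)\in\mathcal V,\ \ q(0)\ne0,\ \text{ the jet of $\xi$ at $0$ lies in }C\}.$$

When the low coefficients of $\gamma$ are fixed, $\bar\varphi$ is a surjective affine function of the others, provided $K$ is large enough. The fiber degrees in Lemma 4.3 can therefore be computed in the variable $\bar\varphi$. By Lemma 4.4, only components with leading cylinder $E$ have points over $\xi_0$.

Let $\Lambda$ be a general linear slice through $\xi_0$ transverse to $E$. Let $\Lambda'$ be a very general affine subspace of the $\bar\varphi$-space, of dimension complementary to the fibers. Then $\kappa$ counts, with multiplicity, the Puiseux series points of $\mathcal C_N\cap(\Lambda\times\Lambda')$ in a variable $\varpi$ such that
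$$\theta_C=\varpi,\qquad\xi\to\xi_0,\qquad\bar\varphi\text{ is bounded}.$$
Their ramification indices are bounded by Lemma 4.3. So is the valuation on them of the function $\theta'_C$ from Lemma 4.4.

*Step 2: the solutions approach disks in $Y$.* Pass to the ultrapower of the Puiseux field along any nonprincipal ultrafilter on the values of $N$. Let $\mathcal O$ be its subring of sequences whose valuations are bounded below. This is a henselian valuation ring. The valuations of the roots of $q$ are bounded away from zero, so $t^{N+1}\bar\varphi$ vanishes in the residue field of $\mathcal O$.

Thus every solution reduces to one of the finitely many Puiseux points $\xi^*$ of $\mathcal Y_C\cap\Lambda$ with $\theta_C=\varpi$ and $\xi^*\to\xi_0$. By Definition 3.4, $\operatorname{Mult}(\theta,C;E)$ of these have no base point. By Lemma 3.5, there are $w$ others if $E=tC$, each with one simple base point, and no others otherwise.

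*Step 3: counting solutions near $\xi^*$.* Factorize at $\xi^*$. At the root $0$, the equation is $h_0=0$, and $\bar\varphi_0$ is free. At a root $a\ne0$, the equation is
$$h_a=a^{N+1}U_a\bar\varphi_a,\qquad U_a=(t/a)^{N+1}.$$
The operator $U_a$ is invertible over $\mathcal O$, while $a^{N+1}$ lies in the maximal ideal. In the variable $U_a\bar\varphi_a$, this equation describes the deformation of $\mathcal V_a$ to the normal cone of $\mathcal Y_a$, at the parameter value $a^{N+1}$.

By conservation of number, we may replace $a^{N+1}$ by $0$. We are then intersecting $\Lambda'$ with a linear transform of the product of the fibers of these normal cones and the $\bar\varphi_0$-space. Since $\Lambda'$ is very general, the intersection points are bounded, and their number is the degree of this product.

If $a$ is not a base point, then $\mathcal Y_a$ and $\mathcal V_a$ are smooth, and the fiber is linear. If $a$ is the simple base point, the germ there is general, because jets at $0$ and at $a$ are independent. Let $c_X$ be the degree of the fiber over a general germ of order one. It does not depend on the chart: along the boundary circle the equations $F$ of two charts differ by an invertible matrix, so their normal cones are linearly isomorphic. Hence $\xi^*$ counts $1$ if it has no base point and $c_X$ if it has one. ∎

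**Theorem 4.6.** *For every Fano manifold $X$ there are smooth functions $\ell(C;Q)\ge0$ of $Q>0$, one for each cylinder, with the following properties, where $\ell$ is extended linearly in $C$.*

1. $\ell(tC;Q)=Q\,\ell(C;Q)$.
2. *If $C$ has order zero, then $\ell(C;Q)=\int_X\widehat\Gamma\,Q^{-c_1}[C]+O(Q^{1/2})$ as $Q\to0$.*
3. *For $0\neq\theta\in R_w$, we have $(\operatorname{ord}_C\theta-wQ\partial_Q)\,\ell(C;Q)=\ell(\theta\circ C;Q)$.*

*Proof.* It suffices to treat cylinders of order zero. Let $C$ be bounded, and apply (4.1) to some $\theta_C$ with $\operatorname{ord}_C\theta=0$. The divisor consists of cylinders with smaller center and components of positive order. The functions $\ell_N^{\rm cl}$ satisfy the same equation without the latter components. By Lemmas 4.2 and 4.3, those components contribute $O(N^AQ^{1/2})$. Integrating from $Q=0$ and inducting on the dimension of the center gives
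$$\ell_N-\ell_N^{\rm cl}=O(N^AQ^{1/2}).$$
Use this for $Q\le N^{-2A}$, and monotonicity for larger $Q$. We obtain $\ell_N(C;Q)\le A(\log N+|\log Q|)^n$. Proposition 4.5 now gives, for any $\theta$,
$$(\operatorname{ord}_C\theta-wQ\partial_Q)\,\ell_N(C;Q)=\tilde\ell_N(\theta\circ C+c_Xw\cdot tC;Q)+O(Q^{1/2}N^{-1/2}).\tag{4.3}$$

We can also apply the degeneration of Lemma 4.3 to $C_N$ itself, with a bounded number of top coefficients. The general fiber is linear. So, by Lemma 4.4, $\ell_N(C)$ equals $\tilde\ell_N(C)$, for any prescribed $N-N'$, plus nonnegative terms that tend to zero. This compares $\ell_N$ with $\ell_{N'}$.

Next we remove the $\log N$. Each $C_N$ is reached from $Y_N$ by a chain of divisors of fixed polynomials. Integrating (4.1) over unit intervals and using monotonicity gives $\ell_N(C;Q)\le A\,\ell_N(\mathbf 1;Q/A)$. For $Q_0\le1$, let
$$\beta_N=\sup_{Q\le Q_0}Q^{1/2}\ell_N(\mathbf 1;Q),$$
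which is finite. On $(0,Q_0]$, the terms of positive order in (4.3) are $O(\beta_NQ^{1/2})$. The same induction as before gives
$$|\ell_N(C;Q)-\ell_N^{\rm cl}(C;Q)|\le A(\beta_N+1)Q^{1/2},\tag{4.4}$$
with $A$ independent of $Q_0$. For $C=\mathbf 1$ this yields $\beta_N\le A+A(\beta_N+1)Q_0$. So $\beta_N$ is bounded if $Q_0$ is small.

The monotone functions $\ell_N(C;\cdot)$ are therefore locally bounded, uniformly in $N$. Take their limit along a nonprincipal ultrafilter. Equation (4.3) passes to the limit in the sense of distributions, which implies smoothness. Multiplying the limit by $e^{c_XQ}$ removes the term $c_Xw\cdot tC$ and gives (3). Property (2) follows from (4.4) and Lemma 4.2. ∎

## 5. Formal operations

**Theorem 5.1.** *For every Fano manifold, $\ell(\mathbf 1;Q)-Z_X(Q)=O(Q^k)$ as $Q\to0$, for all $k$.*

We construct a formal solution of the relations in Theorem 4.6 by localization.

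**Lemma 5.2.** *Fix $d\geq0$ and finitely many pairs $(\theta,C)$. There are classes $I_d(E)\in H^*(X)$, for $E=\mathbf 1$ and for all cylinders occurring in the $C$ and the $\theta\circ C$, such that:*

* *(a) $I_d(E)=0$ if $E$ has order greater than $d$, and $I_d(E)=[t^{-d}E]$ if $E$ has order $d$;*
* *(b) $\big(\operatorname{ord}_C\theta+w(c_1-d)\big)I_d(C)=I_d(\theta\circ C)$, where $w$ is the degree of $\theta$;*
* *(c) $I_d(\mathbf 1)=J_d$.*

*Proof.* *Step 1: a global model.* Let $\pi:X'\to X$ be a bundle of affine spaces with $X'$ affine (Jouanolou's trick), and let $T=\pi^*T_X$. The graph of $\pi$ has an affine neighborhood $U\subset X'\times X$. After shrinking $U$, there is an étale map $\chi:U\to T$ over $X'$ that sends the graph to the zero section and is the identity on normal bundles.

For large $m$, glue $X'\times[Y/\mathbb C^*]\times\mathbb A^1$ to the total space of $T\boxtimes\mathcal O(m\infty)$ over $X'\times(\mathbb P^1\setminus0)$, along $U\times\mathbb C^*$, using $\chi$. A pushout of an open immersion and an étale map is an algebraic stack [Ry]. This one is quasi-separated with affine stabilizers, so its sections over $\mathbb P^1$ form an algebraic stack over $X'$ [HR].

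Near $\infty$, a section is a series $\sum_{k\le m}\chi_kt^k$ with values in $T$. Let $\mathcal Q$ be the algebraic space of sections with $\chi_0=0$. Rescaling of $t$ acts on $\mathcal Q$. There is a fixed component $\mathcal F\cong X'$, consisting of the constant sections with a base point of order $d$ at $0$. Replace $\mathcal Q$ by an invariant finite type neighborhood of $\mathcal F$ with no other fixed points.

A section near $\mathcal F$ lifts uniquely to the first piece over a small disk, and stays in the second piece outside it. So it amounts to a point of $X'$ and a disk $\gamma$ in $Y$, up to units, such that the Laurent coefficients $\chi_k$ of $\chi(\gamma)$ on the boundary circle vanish for $k=0$ and $k>m$. The coefficient $\chi_0$ is submersive along $X'$. For large $m$, the coefficients with $k>m$ are submersive along the Banach factor of Lemma 3.1. Hence, near $\mathcal F$, the spaces $\mathcal Q$ and $\mathcal Y$ agree up to smooth factors, compatibly with our cylinders.

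*Step 2: definition of $I_d$.* Let $\mathcal Q_E^\circ\subset\mathcal Q$ correspond to $\mathcal Y_E^\circ$. The sections of order $d$ at $0$ form the bundle $T_+=\bigoplus_{k=1}^mT\,t^k$, which $\chi$ identifies with $X'\times_XJ_mX$. Localize $[\mathcal Q^\circ_E]$ to $\mathcal F$, multiply by the Euler class of $T_+$, and set the equivariant parameter to $1$. This defines $I_d(E)\in H^*(X')=H^*(X)$, and (a) is immediate.

The function $\theta_C$ is a section of an equivariant line bundle whose first Chern class on $\mathcal F$ is $\operatorname{ord}_C\theta+w(c_1-d)$. By factorization, its divisor on $\mathcal Q_C^\circ$ is $\sum\operatorname{Mult}(\theta,C;E)\,\mathcal Q_E^\circ$. This gives (b).

*Step 3: the virtual class.* Define $\mathcal D$ in the same way as $\mathcal Q$, with $X$ in place of $[Y/\mathbb C^*]$. Allow the domain to carry trees of rational curves over points of $\mathbb A^1$. Impose the open condition that these trees lift to stable maps to $X$. The lift is unique, because a nonconstant tree cannot lie in $U$. The target is smooth over $X'\times\mathbb P^1$, so $\mathcal D$ is a Deligne–Mumford stack with the usual perfect obstruction theory.

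Givental's contraction [Gi2] replaces a tree of degree $e$ by a base point of order $e$. Restricting $\mathcal D$ to the preimage of our neighborhood, we get a proper map $p:\mathcal D\to\mathcal Q$. Indeed, the construction and the valuative criterion are both étale local near the base points, where the target is the projective variety $X$.

The virtual dimension of $\mathcal D$ is $\dim T_++d$. This equals $\dim\mathcal Q$, by Lemma 3.2. Over sections without base points, $p$ is an isomorphism of smooth spaces. The rest of its image has smaller dimension. To see this, note that by Lemma 3.2 only simple base points occur in codimension zero. A simple base point in the image requires a rational curve of anticanonical degree one through the corresponding point of $X$. Such curves do not cover $X$. Therefore
$$p_*[\mathcal D]^{\rm vir}=[\mathcal Q_{\mathbf 1}^\circ].$$

For $d>0$, the fixed locus over $\mathcal F$ is the union of the $X'\times_X\overline M_{0,1}(X,\beta)$ with $c_1\cdot\beta=d$. Its virtual normal bundle consists of $T_+$, the motion of the node, of weight $-1$, and the smoothing of the node, of weight $-1-\psi$. The virtual localization formula [GP] gives (c). We use it in the form of [AKLPR], which needs neither separatedness nor a global embedding. ∎

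*Proof of Theorem 5.1.* Fix $k$. For a cylinder $C$ of order $d'$, choose $\theta\in R_w$ with $w>0$ and $\operatorname{ord}_C\theta=wd'$. Each cylinder in $\theta\circ C$ has larger order, or has the same order and a smaller center. So, starting from $\mathbf 1$, we reach finitely many cylinders of order at most $k$. Apply Lemma 5.2 to them for each $d\le k$, and put
$$r(C)=\ell(C;Q)-\sum_{d\le k}Q^d\int_X\widehat\Gamma\,Q^{-c_1}I_d(C).$$

If $d'>k$, then $r(C)=O(Q^{k+1/2})$. Otherwise, by Theorem 4.6 and Lemma 5.2,
$$r(C)=O(Q^{d'+1/2}),\qquad w(d'-Q\partial_Q)\,r(C)=r(\theta\circ C).$$
Integrating from $0$ and inducting gives $r(C)=O(Q^{k+1/2})$ for all these cylinders. Now take $C=\mathbf 1$. ∎

## 6. B-model

From now on $X$ has a toric test configuration. We regard $M^\vee$ as a sublattice of $\mathbb Z^{r+1}$ through the $u_i$. It contains $\omega$ and $\mathbf w$.

### 6.1. The ring

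The total space of the Gröbner family is normal and Cohen–Macaulay, and $Y_0$ is a principal prime divisor in it. So a rescaling of $\Omega$ generates the relative canonical sheaf. Hence $Y_0$ is Gorenstein, and its canonical generator has degree one. The character of this generator is one of the $u_i$, say $u_0$. It takes the value $1$ on the primitive generator of every ray of $\sigma$.

Put $s=\theta_0$ and $D=\{s=0\}\subset X$. We use charts with this $s$. On $Y_0$, the divisor of $s$ is the toric boundary. So $(X,D)$ is log canonical, by inversion of adjunction [Ka]. By Mustață's theorem [Mu], this means that
$$\operatorname{codim}C\ge\operatorname{ord}_Cs\quad\text{for every cylinder }C.\tag{6.1}$$

**Definition 6.1.** A cylinder is *tight of degree $k$* if both sides of (6.1) equal $k$. Let $\mathcal A$ be the graded free abelian group on the tight cylinders.

Each degree has finite rank. In degree one we have $b=t\mathbf 1$ and the cylinders over the components of $D$. Let $\vartheta$ be the sum of the latter, and put $\Theta=\vartheta+b$.

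Let $E$ be tight of degree $k$. Let $S_E\subset\mathcal Y$ be a general slice transverse to $E$ at a general arc, so $\dim S_E=k$. The Weierstrass polynomial of $s(\gamma)$ defines a map $P:S_E\to\mathbb C^k$. By Lemma 3.2 and (6.1), the fiber over $t^k$ is a single point. So $P$ is finite and surjective as a map of germs.

Let $k=\sum k_i$, and take general small points $a_i$. For the same reason, each disk over $\prod(t-a_i)^{k_i}$ has as its germ at $a_i$ a general arc of a tight cylinder $C_i$ of degree $k_i$. Let $N(C_1,\dots,C_l;E)$ be the number of these disks with given $C_i$. Define
$$C_1\cdot C_2=\sum_EN(C_1,C_2;E)\,E,$$
with unit $\mathbf 1$.

**Lemma 6.2.** *This product is commutative and associative. For every tight $C$:*

1. $b\cdot C=tC$ *and* $\vartheta\cdot C=s\circ C$;
2. *if $C$ has degree $k$, it occurs in $\Theta^k$;*
3. *for some $j$, a power of $b$ occurs in $\Theta^jC$.*

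*Proof.* Commutativity is clear. The number $N(C_1,C_2;E)$ is the multiplicity of $E$ in the limit, as $a_1\to a_2$, of the reduced locus of disks with the given germs. It can therefore be computed with any transverse slice, and with $a_2=0$.

Let $a_1\to a_2$ in the count $N(C_1,\dots,C_l;E)$. Since $P$ is finite, each disk converges to one counted by $N(E',C_3,\dots,C_l;E)$ for some $E'$. By factorization and generic smoothness, $S_E$ is transverse there to the product of these cylinders. So exactly $N(C_1,C_2;E')$ disks converge to it. This proves associativity, and shows that $N(C_1,\dots,C_l;E)$ is the coefficient of $E$ in $C_1\cdots C_l$. Surjectivity of $P$ then gives (2).

Let $C$ have degree $k$. By (6.1), every $E$ in the divisor of $s_C$ is tight. Near a general arc of $E$, a disk in $\mathcal Y_C$ has $P=t^k(t-a)$, so $s_C$ is a unit times $a$. The germ at $a$ has type $b$ exactly on the component described in Lemma 3.5. This gives (1).

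If a tight cylinder $E\subset\overline C$ differs from $C$, then $s_C$ vanishes on it. So $E$ lies in the closure of a cylinder occurring in $\Theta C$. By induction, $E$ occurs in some $\Theta^jC$. Lemma 3.3 now gives (3). ∎

### 6.2. The Landau–Ginzburg potential

**Lemma 6.3.** *There is a nonempty open convex cone $\mathcal K\subset\sigma$ with the following properties. For each integral $p\in\mathcal K$, the arcs with $\operatorname{ord}\theta_i=\langle p,u_i\rangle$ for all $i$ are dense in a tight cylinder $C_p$. Moreover:*

1. $C_p\cdot C_{p'}=C_{p+p'}$.
2. *Let $C$ be tight of degree $k$. If $p$ is far enough from the boundary of $\mathcal K$, depending on $k$, then $C\cdot C_p$ is a combination of the $C_{p+\mathbf m}$ with $\mathbf m\in\sigma$ and $\langle\mathbf m,u_0\rangle=k$.*
3. *For such $p$, write $\vartheta\cdot C_p=\sum c_{\mathbf m}C_{p+\mathbf m}$. Then $\theta_i\circ C_p=\sum c_{\mathbf m}\langle\mathbf m,u_i\rangle C_{p+\mathbf m}$.*
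4. *We have $c_{\mathbf m}>0$ for every primitive ray generator $\mathbf m$ of $\sigma$.*

*Proof.* Choose binomials generating the ideal of $Y_0$. Since $u_0$ is interior to $\sigma^\vee$, we may include for each $i$ a binomial
$$\theta_i\cdot(\text{monomial})-s^l.\tag{6.2}$$
Lift each binomial to a homogeneous element of $I$ by adding a *tail* of larger $\omega$-weight. Let $\widetilde{\mathcal K}\subset\mathbb R^{r+1}$ be the open cone of weights for which every tail monomial is heavier than both terms of its binomial. We use the following observation.

$(*)$ If the values of a valuation on the $\theta_i$ form a vector in $\widetilde{\mathcal K}$, then the two terms of each binomial have equal value. The vector therefore lies in $M^\vee_{\mathbb R}$.

Let $\mathcal K\subset\widetilde{\mathcal K}\cap\sigma$ be a small open cone around $\omega+A\mathbf w$, with $A$ large.

The substitution $\theta_i=t^{\langle p,u_i\rangle}\theta_i'$ turns $Y$ into a flat family over the $t$-line with central fiber $Y_0$. The arcs in question are its sections through the open torus of $Y_0$, where the family is smooth. They form an irreducible set.

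To find its codimension, choose as $y$ a set of $n+1$ of the $\theta_i$ with independent characters. The image of our set in the space of all $y$ has codimension $\sum\langle p,u_i\rangle$, the sum being over the chosen indices. The initial form of $dy/\Omega$ is a nonzero multiple of the character $\sum u_i-u_0$. The computation in Lemma 3.2 gives $\operatorname{codim}C_p=\langle p,u_0\rangle$. So $C_p$ is tight.

For (2), let $E$ occur in $C\cdot C_p$. Counting zeros in the disk gives
$$\operatorname{ord}_E\theta_i\ge\langle p,u_i\rangle,\qquad\operatorname{ord}_Es=\langle p,u_0\rangle+k.$$
If $p$ is far from the boundary, the tail of (6.2) vanishes on $E$ to higher order than $s^l$. Hence $\operatorname{ord}_E\theta_i\le\langle p,u_i\rangle+lk$. By $(*)$, the vector of orders is $p+\mathbf m$ with $\mathbf m$ as claimed. So $E\subset C_{p+\mathbf m}$, and these cylinders have the same codimension.

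The same argument shows that $C_p\cdot C_{p'}$ is a multiple of $C_{p+p'}$. Substitute $\theta_i=t^{\langle p,u_i\rangle}(t-a)^{\langle p',u_i\rangle}\theta_i'$. The disks to be counted become sections of a smooth family. They form a manifold on which $a$ is a coordinate, and $a=0$ is $C_{p+p'}$. So the multiple is $1$, which proves (1).

For (3), the leading coefficients $(\theta_i)_{C_p}$ satisfy the binomial relations on $C_p$. By (6.2), they vanish only where $s_{C_p}$ does. Take a curve germ in $\mathcal Y^\circ_{C_p}$ through a general arc of $C_{p+\mathbf m}$. Along it, $s(\gamma)$ has one nonzero root $a$, and $\theta_i(\gamma)$ has $\langle\mathbf m,u_i\rangle$ nonzero roots $\alpha$. Normalize the valuation by $\operatorname{val}a=1$, and extend it by $\operatorname{val}t=\lambda>0$. Then $\theta_i(\gamma)$ has value
$$\lambda\langle p,u_i\rangle+f_i(\lambda),\qquad f_i(\lambda)=\sum_\alpha\min(\lambda,\operatorname{val}\alpha).$$
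This vector lies in $\widetilde{\mathcal K}$. By $(*)$ and (6.2), $f_i$ is a summand in a sum of concave functions equal to $l\min(\lambda,1)$. So $f_i$ is linear on each side of $\lambda=1$, and every $\alpha$ has valuation $1$. Thus $(\theta_i)_{C_p}$ vanishes to $\langle\mathbf m,u_i\rangle$ times the order of $s_{C_p}$. This proves (3).

For (4), $Y_0$ is smooth at a general point of the divisor belonging to $\mathbf m$. The sections through such points form a divisor in $\mathcal Y^\circ_{C_p}$, along which $(\theta_i)_{C_p}$ vanishes to order $\langle\mathbf m,u_i\rangle$. By (3), this divisor is $C_{p+\mathbf m}$. ∎

**Definition 6.4.** Let $x^{\mathbf m}$ be the monomial given by the class of $\mathbf m$ in $M^\vee/\mathbb Z\mathbf w\cong\mathbb Z^n$. For $p$ far from the boundary of $\mathcal K$, put
$$\Phi(C)=\sum_{\mathbf m}N(C,C_p;C_{p+\mathbf m})\,x^{\mathbf m},\qquad W=\Phi(\vartheta)=\sum c_{\mathbf m}x^{\mathbf m}.$$

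By associativity and Lemma 6.3(1), $\Phi$ is independent of $p$ and is a ring homomorphism. It satisfies $\Phi(C_p)=x^p$ and $\Phi(b)=1$.

By Lemma 6.3(2) and (4), the Newton polytope $\Pi$ of $W$ is the image of $\sigma\cap\{u_0=1\}$. It contains $0$ in its interior. Its dual $\Pi^\vee$ is the moment polytope of the central fiber, so
$$n!\operatorname{vol}\Pi^\vee=\int_Xc_1^n.$$
By Lemma 6.2(3), $-p$ is a sum of exponents of $W$ for every integral $p\in\mathcal K$. So the exponents of $W$ generate the lattice.

## 7. Integrals

**Theorem 7.1.** *There is a constant $\kappa\ge0$ such that, for every tight cylinder $C$ of degree $k$,*
$$\ell(C;Q)=\kappa\,Q^k\int_{\mathbb R^n_{>0}}\Phi(C)\,e^{-QW}\,\frac{dx}{x}.$$

*Proof.* Put $\rho_Q(C)=e^{-Q}Q^{-k}\ell(C;Q)$, and extend linearly. By Theorem 4.6 and Lemma 6.2(1),
$$-\partial_Q\rho_Q(f)=\rho_Q(\Theta f),\qquad\rho_Q(bf)=\rho_Q(f).$$
In particular, $\rho_Q(C)$ is nonnegative and $O(e^{-Q})$ at infinity.

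*Step 1: positivity gives a measure.* Let $B$ be the degree zero part of $(\mathcal A\otimes\mathbb R)[\Theta^{-1}]$. Let $B_+$ be the cone spanned by the elements $C/\Theta^k$. It is closed under products. For $f$ of degree $k\geq1$, set
$$L_Q(f/\Theta^k)=\int_Q^\infty\frac{(Q'-Q)^{k-1}}{(k-1)!}\,\rho_{Q'}(f)\,dQ'.$$
Integration by parts shows that this is a well-defined functional on $B$. It is nonnegative on $B_+$.

For $g=C/\Theta^k$, both $g$ and $1-g$ lie in $B_+$, by Lemma 6.2(2). So the functionals $L$ that are nonnegative on $B_+$ and have $L(1)=1$ form a compact convex set. The decomposition
$$L=L(g\,\cdot)+L((1-g)\,\cdot)$$
shows that its extreme points are ring homomorphisms. By the Krein–Milman and Stone–Weierstrass theorems, $L_Q$ is integration against a unique positive measure $\nu_Q$ on the compact space of homomorphisms $B\to\mathbb R$ that are nonnegative on $B_+$.

The identity $\rho_Q(bf)=\rho_Q(f)$ gives
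$$(b/\Theta)\,\nu_Q=\int_Q^\infty\nu_{Q'}\,dQ'.$$
On the set where $b/\Theta>0$, it follows that $\nu_Q=e^{-Q\Theta/b}\nu$ for a fixed measure $\nu$. The complement has no mass for almost every $Q$. Since the total mass is continuous in $Q$, it has no mass for any $Q$.

*Step 2: the measure lives on the positive torus.* A point with $b/\Theta>0$ is a homomorphism $\phi:\mathcal A\to\mathbb R$ that is nonnegative on cylinders and has $\phi(b)=1$. By Lemma 6.2(3), $\phi(C_p)>0$. By Lemma 6.3(1), $\phi(C_p)=x^p$ for a unique $x\in\mathbb R^n_{>0}$. Then
$$\phi(C)=\phi(C\cdot C_p)/\phi(C_p)=\Phi(C)(x).$$
So $\nu$ is a measure on $\mathbb R_{>0}^n$. Differentiating $L_Q(C/\Theta^k)$ $k$ times gives
$$\ell(C;Q)=Q^k\int\Phi(C)\,e^{-QW}\,d\nu.$$

*Step 3: the measure is invariant.* Put $u=u_i-w_iu_0$. Let $\partial_u$ be the invariant vector field with $\partial_ux^{\mathbf m}=\langle\mathbf m,u\rangle x^{\mathbf m}$. These fields span the Lie algebra of the torus. Take $p$ far from the boundary of $\mathcal K$. Apply Theorem 4.6(3) to $(\theta_i,C_p)$, and subtract $w_i$ times the relation for $(s,C_p)$. By Lemma 6.3(3),
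$$\langle p,u\rangle\,\ell(C_p;Q)=\sum_{\mathbf m}c_{\mathbf m}\langle\mathbf m,u\rangle\,\ell(C_{p+\mathbf m};Q).$$
This says that $\int\partial_u(x^pe^{-QW})\,d\nu=0$ for all $Q$. Put $W'=W+1$. Integrating over $Q\ge1$ against $(Q-1)^{k-1}e^{-Q}$ gives
$$\int\partial_u\big(x^pW'^{-k}e^{-W'}\big)\,d\nu=0\qquad(k\ge1).$$

Choose such vectors $p_1,\dots,p_l$ that span $M^\vee_{\mathbb R}$. Put $z_0=1/W'$ and $z_j=x^{p_j}/W'^{\langle p_j,u_0\rangle}$. These functions take values in $(0,1]$, and their logarithmic derivatives are bounded. They embed $\mathbb R^n_{>0}$ as a closed submanifold of $\mathbb R_{>0}^{l+1}$. The last identity gives
$$\int\partial_u\big(G(z)\,z_1e^{-W'}\big)\,d\nu=0$$
for every polynomial $G$. By approximation, it holds for every $G\in C^1([0,1]^{l+1})$. Every compactly supported $C^1$ function on $\mathbb R^n_{>0}$ has the form $G(z)z_1e^{-W'}$. So $\nu$ is translation invariant, that is, $\nu=\kappa\,dx/x$. ∎

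## 8. Mirror symmetry

**Theorem 8.1.** *Let $X$ be a Fano manifold with a toric test configuration, and let $W$ be the Laurent polynomial of Definition 6.4. Then $W$ is a weak LG model of $X$, and for all $z>0$,*
$$\int_{\mathbb R_{>0}^n}e^{-W/z}\,\frac{dx}{x}=\int_X\big(z^{c_1}z^{\deg/2}J_X(0,-z)\big)\cup\widehat\Gamma_X .$$

*Proof.* Put $\mathcal I(Q)=\int e^{-QW}dx/x$. By Theorems 5.1 and 7.1, $\kappa\mathcal I-Z_X=O(Q^k)$ for all $k$.

The Gauss–Manin system of $W$ is regular holonomic, so its Fourier transform has a regular singularity at $Q=0$ [Sa, Ch. V]. Thus, near $0$, the function $\mathcal I$ is a finite sum of terms $Q^\alpha(\log Q)^j$ times convergent power series. The same is true of $Z_X$. Hence $\kappa\mathcal I=Z_X$ near $0$, and then for all $Q>0$ by analyticity.

We now compare the coefficients of $Q^k(-\log Q)^n$. The Mellin transform of $\mathcal I$ is $\Gamma(\lambda)\int W^{-\lambda}dx/x$. Subdivide the normal fan of $\Pi$ into unimodular cones. For $\lambda=-k+\epsilon$, the integral over each cone takes the form
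$$\int_{(0,1]^n}W^k\,x^{\epsilon h}\,g(x)^{-\epsilon}\,\frac{dx}{x}.$$
Here all $h_i>0$, and $g$ is a polynomial that is positive on $[0,1]^n$. The meromorphic continuation of this integral has a pole of order at most $n$ at $\epsilon=0$. The coefficient of $\epsilon^{-n}$ is $[W^k]_0/\prod h_i$. The numbers $1/\prod h_i$ add up to $n!\operatorname{vol}\Pi^\vee=\int_Xc_1^n$. So the coefficient of $(-\log Q)^n$ in $\mathcal I$ is
$$\frac1{n!}\int_Xc_1^n\cdot\sum_k[W^k]_0\frac{(-Q)^k}{k!}.$$
In $Z_X$ it is $\frac1{n!}\int_Xc_1^n\cdot G_X(-Q)$. The constant terms give $\kappa=1$, and the remaining terms show that $W$ is a weak LG model. ∎

**Corollary 8.2.** *Let $X$ be a Fano manifold that is deformation equivalent to one with a toric test configuration. Let $W_1$ be any weak LG model of $X$ with nonnegative coefficients. Assume that its exponents generate the lattice and that its Newton polytope has $0$ in its interior. Then $W_1$ has $n$ variables and satisfies (1.1).*

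*Proof.* Both $Z_X$ and $G_X$ are deformation invariant, and $W$ satisfies the hypotheses on $W_1$. So it suffices to show that, under these hypotheses, the period determines the positive real integral.

Suppose $W_1$ has $n_1$ variables. In logarithmic coordinates on the positive torus it is proper and strictly convex. Let $T$ be its minimum. Laplace's method gives
$$\int e^{-QW_1}\frac{dx}{x}\sim e^{-TQ}Q^{-n_1/2}\sum_ja_jQ^{-j}\qquad(Q\to\infty),$$
with $a_0>0$.

The period is the average of $e^{QW_1}$ over the compact torus through the minimum point. Because the exponents generate the lattice, $\operatorname{Re}W_1$ attains its maximum on that torus only at this point. Hence
$$G_X(Q)\sim(2\pi)^{-n_1}e^{TQ}Q^{-n_1/2}\sum_ja_j(-Q)^{-j}.$$
So $G_X$ determines $n_1$, $T$ and all the $a_j$.

The volume of $\{W_1\le T+u\}$ is $u^{n_1/2}$ times a function that is real analytic on $[0,\infty)$, because the minimum is the only critical point. The Taylor coefficients of this function at $0$ are $a_j/\Gamma(n_1/2+j+1)$. So $G_X$ determines this volume for every $u$, and hence determines the integral. ∎

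Iritani [Ir3, §4] shows that (1.1) implies the Gamma conjecture for anticanonical sections, by a Laplace transform. Combining his theorem with Theorem 8.1 gives the following.

**Corollary 8.3.** *In the setting of Theorem 8.1, let $H\subset X$ be a smooth anticanonical hypersurface. For all sufficiently large $u$,*
$$u\int_{\mathbb R^n_{>0}\cap\{W=u\}}\frac{dx/x}{dW}=\sum_{d\ge0}u^{-d}\int_H\widehat\Gamma_H\,u^{c_1}J_d\prod_{k=1}^d(c_1-k),$$
*where $c_1$ and $J_d$ are restricted from $X$.*
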